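\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{Rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[The density of minimal cones]{The density of topologically nontrivial minimal cones in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that a stationary hypercone in $\R^{n+1}$ has density greater than $\sqrt2$ whenever some component of its complement is not contractible. The dimension and the singular set are arbitrary, no stability is assumed, and $\sqrt2$ is the best constant independent of $n$. Ilmanen and White obtained this bound for area minimizing cones with an isolated singularity, and Bernstein and Wang for regular minimal cones with $n\le6$. It follows that the Solomon--Yau conjecture is asymptotically true for minimal hypersurfaces of spheres which are not homology spheres. The proof is based on the Dirichlet problem for translating graphs over mean convex domains.
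\end{abstract}
\maketitle

\section{Introduction}
In this paper we bound the density of minimal cones from below. We use the following terminology.

\begin{Def}
A \emph{minimal cone} is a nonzero stationary integral $n$-varifold $C$ in $\R^{n+1}$, $n\ge2$, which is invariant under dilations. Its density at the origin is written $\Theta(C)$. We call $C$ \emph{topologically nontrivial} if some component of $\R^{n+1}\setminus\spt C$ is not contractible.
\end{Def}

The cone over a closed embedded minimal hypersurface $\Gamma\subset S^n$ has density $|\Gamma|/|S^{n-1}|$. By the Mayer--Vietoris sequence it is topologically nontrivial unless $\Gamma$ is an integral homology sphere.

The Solomon--Yau conjecture \cite{Yau,IW} predicts that, after the equator, the least area in $S^n$ is attained by a Clifford hypersurface. The corresponding densities tend to $\sqrt2$ from above as $n\to\infty$. The problem we consider, which goes back to Ilmanen and White \cite{IW}, is whether
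\begin{equation}\label{problem}
\Theta(C)>\sqrt2\quad\text{for every topologically nontrivial minimal cone } C.
\end{equation}

Three theorems are closest to this problem. Marques and Neves \cite{MN} proved the Solomon--Yau conjecture in $S^3$. Ilmanen and White \cite{IW} proved \eqref{problem} for area minimizing cones with an isolated singularity. Bernstein and Wang \cite{BW} proved it for minimal cones with an isolated singularity when $n\le6$. For general minimal hypersurfaces in higher dimensions there are bounds such as that of Cheng, Li and Yau \cite{CLY}, which tends to $1$ as $n\to\infty$. To our knowledge \eqref{problem} has remained open for $n\ge7$, even for smooth links.

Let $\lambda_k=(k/2\pi e)^{k/2}|S^k|$ be the entropy of the round $k$-sphere. By Stone \cite{St},
\[
2>\lambda_1>\tfrac32>\lambda_2>\lambda_3>\cdots,\qquad \lim_{k\to\infty}\lambda_k=\sqrt2 .
\]
Our main result settles \eqref{problem}.

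\begin{theorem}\label{main}
Every topologically nontrivial minimal cone $C$ in $\R^{n+1}$ satisfies $\Theta(C)\ge\lambda_n>\sqrt2$.
\end{theorem}

\begin{cor}
A closed embedded minimal hypersurface $\Gamma\subset S^n$ which is not an integral homology sphere satisfies $|\Gamma|>\sqrt2\,|S^{n-1}|$.
\end{cor}

Our starting point is an idea of Gao and Zhou \cite{GZ}. Over a mean convex domain containing no closed minimal hypersurface (their NCM condition) one can solve the translating mean curvature equation, and the resulting family of graphs controls area. We apply this to domains with singular boundary. A small capillary term replaces the NCM condition in the existence proof. The translates of the graph then converge to a monotone flow, which runs until it meets a minimal hypersurface. Below the level $\lambda_n$ this flow is smooth and so preserves topology.

The principle that a change of topology in a mean convex flow costs the entropy of a cylinder is due to \cite{IW}. The use of self-expanders, of monotone flows between them and of a mountain pass is due to \cite{BW,BW2}. The main difficulty for $n\ge7$ is that the expanders may be singular, and topology could change at their singular points.

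We overcome it by studying a counterexample of least density. We perturb it to a smooth cone of strictly smaller entropy. All singularities of the expanders of the new cone are then topologically trivial, and we show that this makes the sides of these expanders uniformly locally contractible. Consequently there are two ordered expanders of different topological type with no expander between them. This gap has the NCM property in a weighted sense, and a mountain pass argument shows that it cannot exist.

Section 2 constructs the flow from translating graphs. Section 3 proves local contractibility, and Section 4 perturbs the cone. In Section 5 we find the two expanders, and in Section 6 we prove Theorem \ref{main}. Section 7 discusses sharpness. Appendix A contains a curvature estimate for translating graphs.

\section{Translating graphs over mean convex domains}
\subsection{Preliminaries}
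For an $m$-dimensional surface or measure $\mu$ in a Euclidean space put
\[
F_{x,\tau}(\mu)=(4\pi\tau)^{-m/2}\int e^{-|y-x|^2/4\tau}\,d\mu(y),\qquad \lambda(\mu)=\sup_{x,\tau}F_{x,\tau}(\mu).
\]
For a minimal cone, $F_{x,\tau}(C)$ is nondecreasing in $\tau$ and $\lambda(C)=\Theta(C)$. If $F_{x,\tau}(C)=\Theta(C)$ for some $x\ne0$, then $C$ splits off the line $\R x$.

We use freely Allard's theorems and dimension reduction \cite{Si}, Huisken's monotonicity formula and its localization \cite{Hu,Ec}, compactness and local regularity for Brakke flows \cite{Br,Il94,Wh05}, and the comparison principle for level set flows \cite{ES,CGG}.

\begin{lem}\label{flat}
A stationary integral hypercone of density less than $3/2$ is a multiplicity one hyperplane if its dimension is at most two or its regular part is flat.
\end{lem}
\begin{proof}
In dimension one the cone has at most two rays. By induction on the dimension, applied to tangent cones away from the vertex, the link is smooth. It is then totally geodesic, and the density bound allows only one great sphere.
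\end{proof}

We work in three weighted manifolds $(N,\psi)$:
\[
\text{(E)}\ \ (\R^{n+1},0),\qquad \text{(S)}\ \ (S^n,0),\qquad \text{(G)}\ \ (\R^{n+1},|x|^2/4).
\]
Write $\dv_\psi X=\dv X+D\psi\cdot X$ and $\Delta_\psi=\dv_\psi D$. The boundary of a domain with outward normal $\nu$ has $A=D\nu$, $H=\operatorname{tr}A$ and $H_\psi=H+D\psi\cdot\nu$. In case (G), solutions of $H_\psi=0$ are the self-expanders. For an open set $D$ let $d_D=\dist(\cdot,N\setminus D)$ and $D^*=N\setminus\overline D$.

\begin{Def}
Let $0<h\le1$. A nonempty open set $D\neq N$ is \emph{$h$-admissible} if every smooth domain contained in $D$ has $H_\psi\ge-h/2$ wherever its boundary touches $\partial D$. A Radon measure $\mu_0$ is a \emph{boundary measure} for $D$ if
\[
\limsup_{r\to0}\frac1r\int_{\{0<d_D<r\}}\phi\le\int\phi\,d\mu_0\qquad\text{for all }0\le\phi\in C_c(N).
\]
\end{Def}

By the usual comparison along minimizing segments, an $h$-admissible set satisfies $\Delta_\psi d_D\le(h+d_D)/2$ in $D$ in the viscosity sense.

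\subsection{The Dirichlet problem}
Fix $T\ge4$ and set $\theta=h/T$ and $L=T/2h$. For $0<\e<1$ consider
\begin{equation}\label{dir}
\left\{\begin{aligned}
-\dv_\psi\Big(\frac{Du}{\omega}\Big)+h+\theta u&=\frac1\omega&&\text{in }D,\qquad \omega=\sqrt{\e^2+|Du|^2},\\
u&=0&&\text{on }\partial D.
\end{aligned}\right.
\end{equation}
Without $\psi$ and the term $h+\theta u$, this is the equation of \cite{GZ} for $-u/\e$ with speed $1/\e$. It is also the elliptic regularization of \cite{ES,Il94}.

\begin{pro}\label{exist}
If $D$ is bounded and $h$-admissible, then \eqref{dir} has a solution $u\in C^\infty(D)\cap C(\overline D)$ with $0\le u\le Ld_D$ and $|Du|\le L$.
\end{pro}
\begin{proof}
After multiplication by $\omega$ the equation is elliptic and strictly increasing in $u$. So the comparison principle holds for viscosity solutions (see \cite{CIL}, and \cite{AFS} for the sphere). The function $0$ is a subsolution. The function $Ld_D$ is a supersolution, because $\theta L=1/2$ and $h/2\ge1/L$. Perron's method gives a continuous solution between them.

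In cases (E) and (G), $u(\cdot+a)-L|a|$ is a subsolution for every vector $a$. Indeed the translation changes the drift term by at most $\frac12|a||Du|\le\theta L|a|\omega$. Comparison on $D\cap(D-a)$ shows that $u$ is $L$-Lipschitz. In case (S) we use rotations instead. Thus $u$ solves a uniformly elliptic quasilinear equation, and it is smooth by interior regularity.
\end{proof}

Let $D$ be any $h$-admissible set. Solve \eqref{dir} on $D\cap B_j$, or on $D$ in case (S), with $\e=\e_j\to0$. A subsequence of the solutions $u_j$ converges locally uniformly to a function $u$. It is a viscosity solution of the limiting equation, and in particular $u>0$ in $D$. We call
\[
D_t=\{u>t\},\qquad M_t=\{u=t\},\qquad 0<t<T,
\]
the \emph{$(h,T)$-flow} of $D$. In the level set sense it moves inward with speed
\begin{equation}\label{speed}
V=H_\psi+h+\theta t,\qquad h\le h+\theta t\le2h .
\end{equation}
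Proposition \ref{exist} gives
\begin{equation}\label{deep}
d_D\ge 2ht/T\quad\text{on }\{u\ge t\}.
\end{equation}
In case (G), the surfaces $\sqrt s\,M_{\log s}$ move by mean curvature with a forcing term at most $2h/\sqrt s$. Comparison with shrinking balls gives
\begin{equation}\label{balls}
\{d_D>\varrho(t)\}\subset e^{t/2}D_t\subset\{\dist(\cdot,D)\le\varrho(t)\},
\end{equation}
where $\varrho(t)=\sqrt{2n(e^t-1)}+4h(e^{t/2}-1)$. In case (E) it gives $\{d_D>\sqrt{2nt}+2ht\}\subset D_t$.

\subsection{Regularity}
The flow is \emph{regular} on an open interval $I$ if $u_j\to u$ smoothly and $Du\ne0$ on $u^{-1}(I)$. For $s\in I$ we then write $\mu_s$ for the area measure of $M_s$. For $s=0$, $\mu_0$ is a boundary measure for $D$. If $t>s$, define
\[
\Xi_s(x,t,\tau)=\begin{cases}
e^{h^2(t-s)}F_{x,\tau+t-s}(\mu_s)&\text{(E)},\\
e^{(h+n)^2(t-s)}F_{x,\tau+t-s}(\mu_s)&\text{(S)},\\
e^{h^2(t-s)}F_{e^{(t-s)/2}x,\ e^{t-s}(1+\tau)-1}(\mu_s)&\text{(G)}.
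\end{cases}
\]
A forcing term of size $f$ contributes the factor $\exp(\frac14\int f^2\,dt)$ to Huisken's formula. Hence smooth solutions of \eqref{speed} satisfy
\begin{equation}\label{mono}
F_{x,\tau}(M_t)\le\Xi_s(x,t,\tau).
\end{equation}
In case (S) we regard the flow as a forced flow in $\R^{n+1}$, and in case (G) we use the change of variables above.

\begin{theorem}\label{reg}
Let $s=0$, or let $s$ lie in an interval of regularity. Let $I\subset(s,T)$ be an open interval. Suppose that $\Xi_s(x,t,\tau)\le\Lambda<\lambda_n$ for all $x$, all $t\in I$ and all $0<\tau\le\tau_0$. Then the flow is regular on $I$ and \eqref{mono} holds there. On each compact $I'\subset I$,
\begin{equation}\label{Vbound}
V=1/|Du|\le c\,(1+|D\psi|),\qquad c=c(n,h,T,\Lambda,\tau_0,I,I').
\end{equation}
For $t<t'$ in $I$, the inclusions $D_{t'}\subset D_t$ and $D_t^*\subset D_{t'}^*$ are homotopy equivalences. If $\inf I=0$, then $\limsup_{t\to0}\int\phi\,d\mu_t\le\int\phi\,d\mu_0$ for $0\le\phi\in C_c(N)$.
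\end{theorem}
\begin{proof}
The translates $G^j_t=\{(x,z):u_j(x)=t+\e_jz\}$ form a smooth flow in $N\times\R$. Its speed is $V=1/\omega=H_\psi+h+\theta u_j$. For $t>0$ their boundaries leave every compact set as $j\to\infty$.

\emph{Step 1. Area.} The translates are the leaves of a foliation with unit normal $\nu_j=(-Du_j,\e_j)/\omega$. On compact sets $\dv\nu_j=H$ is bounded below, uniformly in $j$. Let $0\le\phi\in C^1_c(N\times\R)$. Apply the divergence theorem to $\phi\min\{d_D/r,1\}\nu_j$ on $\{u_j<\sigma+\e_jz\}$ and let $r\to0$. This gives
\[
\limsup_{j\to\infty}\int_{G^j_\sigma}\phi\le\iint\phi\,d\mu_0\,dz+c(\phi)\,\big|\spt\phi\cap\{0<u\le2\sigma\}\big| .
\]
The last term tends to $0$ with $\sigma$. If $s>0$, we have instead $G^j_s\to M_s\times\R$ smoothly.

Now apply the localized monotonicity formula to $G_t^j$, starting at time $\sigma$ or $s$. Let $j\to\infty$, then $\sigma\to0$, and then let the radius of localization tend to infinity. We obtain
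\begin{equation}\label{Gj}
F_{(x,z),\tau}(G^j_t)\le\Xi_s(x,t,\tau)+o(1)\qquad(j\to\infty),
\end{equation}
uniformly for bounded $(x,z,\tau)$ and for $t$ in compact subsets of $I$.

\emph{Step 2. Curvature.} We claim that $|A|\le c(1+|D\psi|)$ on any given compact part of $G^j_t$, for $t\in I'$ and large $j$, with $c$ as in \eqref{Vbound}. Otherwise point selection and parabolic rescaling produce an ancient mean curvature flow of hypersurfaces in a Euclidean space, with bounded curvature and not flat. The drift and the forcing disappear in this limit. By \eqref{Gj} its entropy is at most $\Lambda<2$, so it is properly embedded with multiplicity one. It satisfies $\nu\cdot\partial_z\ge0$, and $|A|\le c'H$ by Theorem \ref{app}.

Take a tangent flow at $-\infty$. It is given by an integral self-shrinker $\Sigma$ of entropy at most $\Lambda<3/2$. The convergence is smooth near the regular points of $\Sigma$, so $|A|\le c'H\le c'|X|/2$ at each regular point $X$. Hence all tangent cones of $\Sigma$ have flat regular part, and $\Sigma$ is smooth by Lemma \ref{flat}.

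A complete embedded shrinker with $H\ge0$ and polynomial volume growth is a hyperplane or a round $S^k\times\R^l$ \cite[Theorem 0.17]{CM}. Since $\nu\cdot\partial_z\ge0$, $\Sigma$ is not compact, so $k\le n$. The cylinders are then excluded by $\Lambda<\lambda_n$. So $\Sigma$ is a multiplicity one hyperplane and the ancient flow is flat. This contradiction proves the claim.

\emph{Step 3.} Higher derivative bounds follow, and $V$ is locally bounded above and away from zero. So $u_j\to u$ smoothly on $u^{-1}(I)$ and \eqref{Vbound} holds. Step 1 now gives \eqref{mono} and the last assertion. The field $Du/|Du|^2$ has at most linear growth on $u^{-1}(I')$. Its flow identifies $u^{-1}(I')$ with $M_t\times I'$, which gives the homotopy equivalences.
\end{proof}

\section{Minimal boundaries and local contractibility}
\subsection{Boundaries of small entropy}
\begin{Def}
For $\Lambda<\lambda_n$ and $\kappa\ge0$, let $\cB(\Lambda,\kappa)$ be the class of open sets $U\subset\R^{n+1}$ such that $\partial U=\partial U^*$ is the support of a multiplicity one integral varifold with $|H|\le\kappa$ and entropy at most $\Lambda$.
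\end{Def}

We write $U_j\to U$ if $\partial U_j\to\partial U$ locally in the Hausdorff sense and $\chi_{U_j}\to\chi_U$ off $\partial U$. Every compact subset of $U$ then lies in $U_j$ for large $j$.

The class $\cB(\Lambda,\kappa)$ is compact, with $\emptyset$ and $\R^{n+1}$ allowed as limits. Indeed a varifold limit has multiplicity one. Near its regular points, which are dense, $\partial U_j$ is a single graph separating $U_j$ from $U_j^*$. By Lemma \ref{flat}, the singular set of $\partial U$ has dimension at most $n-3$.

By the maximum principle for varifolds, $U$ is $h$-admissible in case (E) if $\kappa\le h/2$. Moreover $\cH^n|_{\partial U}$ is a boundary measure. This holds because the Minkowski content of $\partial U$ equals its area \cite[Theorem 2.104]{AFP}, while the lower content on each side is at least the perimeter. The same remarks apply in cases (S) and (G).

We need the following maximum principles.

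\begin{theorem}[\cite{SW,Il96}]\label{smp}
Let $M_1,M_2$ be the supports of stationary integral $m$-varifolds in a Riemannian $(m+1)$-manifold.
\begin{enumerate}
\item If $M_1$ is smooth near $p\in M_1\cap M_2$ and $M_2$ lies locally on one side of it, then $M_2$ contains a neighborhood of $p$ in $M_1$.
\item If $\cH^{m-2}(M_1\cap M_2)=0$, then $M_1\cap M_2=\emptyset$.
\item If $M_1$ is connected and its singular set is $\cH^{m-2}$-null, then its regular part is connected.
\end{enumerate}
\end{theorem}

Let $C$ be a minimal cone with $\Theta(C)<\lambda_n$. Its link is connected, since each component contributes at least $1$ to the density. So the regular part of $C$ is connected. It is a properly embedded hypersurface in the simply connected complement of the singular set. Hence $\R^{n+1}\setminus \spt C$ has exactly two components, and both belong to $\cB(\Theta(C),0)$.

\subsection{Pushing away from the boundary}
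\begin{lem}\label{push}
For $\Lambda<\lambda_n$ there are $h,c>0$ with the following property. If $U\in\cB(\Lambda,h/2)$, then every compact subset of $U$ can be deformed inside $U$ into $\{d_U\ge h\}$ by a homotopy moving points at most a distance $c$.
\end{lem}
\begin{proof}
Choose $h$ with $e^{4h^2}\Lambda<\lambda_n$. By Theorem \ref{reg}, the $(h,4)$-flow of $U$ in case (E) is regular on $(0,4)$. There is $t_1=t_1(n,h)>0$ with $\{d_U\ge h/2\}\subset\{u>t_1\}$. By \eqref{deep}, $\{u\ge2\}\subset\{d_U\ge h\}$.

Follow $Du/|Du|^2$ until $u\ge2$. This deforms $\{d_U\ge h/2\}$ into $\{d_U\ge h\}$, with displacement at most $c_1(n,\Lambda)$ by \eqref{Vbound}. By scaling, $\{d_U\ge2^{-i-1}h\}$ deforms into $\{d_U\ge2^{-i}h\}$ with displacement at most $2^{-i}c_1$, for every $i\ge0$. Compose finitely many of these deformations.
\end{proof}

\begin{cor}\label{semi}
Let $U_j\in\cB(\Lambda,\kappa_j)$ with $\kappa_j\to0$, and suppose $U_j\to U$ with $U$ contractible. Then there is $R$ such that, for large $j$, every compact subset of $U_j\cap B_1$ contracts to a point in $U_j\cap B_R$.
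\end{cor}
\begin{proof}
For large $j$, Lemma \ref{push} deforms such a set into $\{d_U\ge h/2\}\cap\overline B_{1+c}$. This fixed set contracts within a compact subset of $U$, and that subset lies in $U_j$ for large $j$.
\end{proof}

\subsection{A counterexample of least density}
From here to the end of Section 6 we assume that Theorem \ref{main} is false, and $n$ is the least dimension in which it fails. By Lemma \ref{flat}, $n\ge3$. Let $\Theta_*<\lambda_n$ be the infimum of the densities of topologically nontrivial minimal cones in $\R^{n+1}$.

An open set is contractible if all its compact subsets contract in it, by Whitehead's theorem. Take a minimizing sequence of cones with non-contractible sides $E_j\to E$. By Corollary \ref{semi} and scaling, $E$ is not contractible. We fix $E$ and put
\[
C=\partial E,\qquad \Gamma=C\cap S^n,\qquad\text{so that }\ \Theta(C)=\Theta_*.
\]
Since $\Theta_*<\lambda_{n-1}$, the choice of $n$ shows that $C$ does not split off a line. Therefore
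\begin{equation}\label{strict}
F_{x,\tau}(C)<\Theta_*\qquad\text{for all }x\ne0,\ \tau>0 .
\end{equation}

\begin{theorem}\label{inj}
Let $U\in\cB(\Lambda,\kappa)$, $Y\subset\R^{n+1}$ and $k\ge0$. Suppose that
\[
\sup\{F_{x,\tau}(\partial U):x\in Y,\ \tau\le1\}<\Theta_* .
\]
Then there is $\delta>0$ such that any map $S^k\to U\cap Y$ which is null-homotopic in $Y\cap\{\dist(\cdot,U)<\delta\}$ is null-homotopic in $U$.
\end{theorem}
\begin{proof}
We first claim that there is $J$ such that, for $x\in Y$ and $r\le1/J$, every compact subset of $U\cap B_r(x)$ contracts in $U\cap B_{Jr}(x)$. If not, choose counterexamples $x_j,r_j$ for $J=j$. A subsequence of $(U-x_j)/r_j$ converges to a set $U_\infty$. It is either $\R^{n+1}$ or has stationary boundary of entropy less than $\Theta_*$.

In the second case a blow-down of $U_\infty$ is a side of a minimal cone of density less than $\Theta_*$, and so is contractible. Corollary \ref{semi}, applied to the blow-down sequence, shows that $U_\infty$ is contractible. In either case a second application of Corollary \ref{semi} contradicts the choice of $x_j,r_j$.

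Now let $f$ be the given null-homotopy, defined on a $(k+1)$-disk. Triangulate the disk so that every simplex has image of diameter less than $\delta$. Keep $f$ on the boundary sphere. Send each interior vertex to a point of $U$ within $\delta$ of its image. Extend into $U$ over the remaining simplices, by induction on their dimension, using the claim. Each of the $k+1$ steps multiplies diameters by a bounded factor, so this is possible for small $\delta$.
\end{proof}

\section{A smooth cone of smaller entropy}
In this section we perturb $C$. The argument is modelled on the entropy instability of \cite{CM}.

\begin{theorem}\label{perturb}
There are open cones $E'$ with smooth connected link such that $C'=\partial E'$ satisfies $\lambda(C')<\Theta_*$. They can be chosen so that $E'\to E$ and $\cH^n|_{C'}\to\cH^n|_C$.
\end{theorem}
\begin{proof}
\emph{Step 1. A direction of decrease.} On the regular part of $\Gamma$ the second variation of area is $Q(f)=\int|\nabla f|^2-(|A|^2+n-1)f^2$. The functions $\nu_e=\nu\cdot e$ satisfy $\Delta\nu_e=-|A|^2\nu_e$. The functions $g=a+\nu_e$, with $(a,e)\in\R\times\R^{n+1}$, form a space of dimension $n+2$. Indeed, a nontrivial relation $g\equiv0$ makes $C$ split if $a=0$, and makes it flat if $a\neq0$.

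For a cutoff $\chi$ supported in the regular part, integration by parts gives
\begin{align*}
\int|\nabla(\chi g)|^2-|A|^2\chi^2g^2&=\int g^2|\nabla\chi|^2-a^2\chi^2|A|^2-2a\chi\nabla\chi\cdot\nabla\nu_e\\
&\le\int(g^2+|e|^2)|\nabla\chi|^2 .
\end{align*}
The singular set of $\Gamma$ is $\cH^{n-3}$-null, so we can take $\chi\to1$ with $\int|\nabla\chi|^2\to0$. Thus $Q$ is negative definite on an $(n+2)$-dimensional space of compactly supported smooth functions. Choose $f\ne0$ in this space with $\int f\nu=0$. Let $\Gamma^s$ be the normal graph of $sf$, let $\Omega^s$ be its side corresponding to $E\cap S^n$, and let $C^s$ be the cone over $\Gamma^s$.

The function $(x,s)\mapsto F_{x,1}(C^s)$ is smooth and is critical at $(0,0)$. Its second derivative in $s$ is a positive multiple of $Q(f)$. Its mixed derivatives are multiples of $\int f\nu=0$. Its second derivative in the direction $e$ is a negative multiple of $\int\nu_e^2$. So $(0,0)$ is a strict local maximum. Together with \eqref{strict}, this shows that for each $R$ and all sufficiently small $s\ne0$,
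\begin{equation}\label{near}
\max_{|x|\le R}F_{x,1}(C^s)<\Theta_* .
\end{equation}

\emph{Step 2. Smoothing.} By \eqref{strict}, the maximal density of $\Gamma$ is less than $\Theta_*$. By monotonicity and compactness there are $\Theta_1<\Theta_*$ and $\tau_0>0$ such that $F_{x,\tau}(\Gamma^s)\le\Theta_1$ for all $x$, all $\tau\le2\tau_0$ and all small $s$. Fix $\Theta_2\in(\Theta_1,\Theta_*)$.

For small $s$ the set $\Omega^s$ is $1$-admissible in case (S). By Theorem \ref{reg}, its $(1,4)$-flow $\Gamma^s_t$ is smooth for small $t>0$ and satisfies $F_{x,\tau}(\Gamma_t^s)\le\Theta_2$ for $\tau\le\tau_0$. As $t\to0$ it converges to $\Gamma^s$ in the Hausdorff sense, and in measure by Theorem \ref{reg} and lower semicontinuity of perimeter. Both sides of $\Gamma^s$ are connected, and the flow is an isotopy for small $t>0$. So both sides of $\Gamma_t^s$ are connected, and hence so is $\Gamma^s_t$.

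Let $C'$ be the cone over $\Gamma^s_t$. In polar coordinates,
\[
F_{x,1}(C')=\int_0^\infty\frac{e^{-(r-|x|)^2/4}}{\sqrt{4\pi}}\Big(\frac r{|x|}\Big)^{\frac{n-1}2}F_{x/|x|,\,1/(r|x|)}(\Gamma^s_t)\,dr .
\]
So there is $R$, independent of small $s$ and $t$, such that $F_{x,1}(C')\le(\Theta_2+\Theta_*)/2$ for $|x|\ge R$. Choose $s$ so that \eqref{near} holds, and then $t$ so small that \eqref{near} holds for $C'$. Since $C'$ is a cone, $\lambda(C')=\sup_xF_{x,1}(C')<\Theta_*$.
\end{proof}

\section{Self-expanders}
From now on all flows are taken in case (G). Fix
\[
\Theta_*<\Lambda_0<\Lambda_1<\lambda_n,\qquad K=2\sqrt{2n}+1 .
\]
Let $E'$ be a cone from Theorem \ref{perturb}, to be specified in Theorem \ref{types}. An open set is \emph{$a$-close} to $E'$ if it coincides with $E'$ on $\{\dist(\cdot,C')>a\}$.

\subsection{The ends}
\begin{Def}
Let $\cS$ be the class of open sets $U$ which are $K$-close to $E'$ and for which $\partial U=\partial U^*$ is the support of a multiplicity one integral varifold with $H_\psi=0$ and entropy at most $\Lambda_1$.
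\end{Def}

\begin{lem}\label{ends}
For each $\delta>0$ there are $\ell,R,h_0>0$ with the following property. Let $M_t$, $-\ell\le t<1$, be either a smooth flow with speed $H_\psi+f(t)$, where $f$ is affine and $0\le f\le2h_0$, or a fixed integral varifold with $H_\psi=0$. Suppose each $M_t$ has entropy at most $\Lambda_1$, lies within distance $K$ of $C'$, and separates $\{d_{E'}>K\}$ from $\{d_{(E')^*}>K\}$. Then
\begin{enumerate}
\item outside $B_R$, $M_0$ is a normal graph over $C'$ of $C^2$ norm at most $\delta$;
\item $\lambda(M_0)\le\lambda(C')+\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
Take such flows $M^j_t$ with $\ell\to\infty$ and $h_0\to0$, and points $x_j\in C'$ with $|x_j|\to\infty$. A subsequence of $\sqrt s\,M^j_{\log s}-x_j$ converges to an integral Brakke flow on $0<s<e$. At time $s$ it lies within $K\sqrt s$ of a hyperplane, so by the avoidance principle it lies in that hyperplane. Its multiplicity is at least one by the separation hypothesis, and at most one by the entropy bound. By local regularity the convergence is smooth at $s=1$. This proves (1).

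If (1) holds with $\delta'$ and $R'$ at some time, then at that time
\[
F_{x,\tau}\le(1+c\delta')\lambda(C')+c(R')^n\tau^{-n/2}\qquad\text{for all }x\text{ and all }\tau\ge1 .
\]
Apply this at a time $-\ell'$ with $\delta'$ small and $\ell'$ large, and use \eqref{mono}. After increasing $\ell$ and decreasing $h_0$ we obtain (2).
\end{proof}

\begin{cor}\label{class}
The class $\cS$ has the following properties.
\begin{enumerate}
\item There is $\kappa$ with $\cS\subset\cB(\lambda(C'),\kappa)$. Every $U\in\cS$ is $\sqrt{2n}$-close to $E'$.
\item $\cS$ is compact, and boundaries converge in the Hausdorff distance of all of $\R^{n+1}$.
\item The ends of two members of $\cS$ are at distance $O(|x|^{-3})$ from each other.
\item If $U^-\subsetneq U^+$ belong to $\cS$, then $\partial U^-\cap\partial U^+=\emptyset$.
\end{enumerate}
\end{cor}
\begin{proof}
Lemma \ref{ends} applies with every $\delta$. Together with comparison of the flow $\sqrt s\,\partial U$ with spheres, this gives (1) and (2).

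Over $C'\cap(B_2\setminus B_{1/2})$ and for small $s$, the flows $\sqrt s\,\partial U$ are graphs of small gradient. They solve the same parabolic equation with zero initial data. By Schauder estimates they are smooth up to $s=0$, so two of them differ by $O(s^2)$. Taking $s=|x|^{-2}$ gives (3).

No compactly supported varifold has $H_\psi=0$, as one sees by testing with the field $x$. The end of $\partial U$ is connected. So $\partial U$ is connected, and so is its regular part. If $\partial U^-$ and $\partial U^+$ met at a regular point of either, they would coincide by Theorem \ref{smp}(1). Hence they meet only in singular points, and (4) follows from Theorem \ref{smp}(2).
\end{proof}

\subsection{The limit of the flow}
\begin{pro}\label{limit}
Let $h_i\to0$, $b_i\ge0$ and $t_i=\log(1+b_i^2)$, with $h_i^2t_i\to0$. Let $D^i$ be $h_i$-admissible and $\sqrt{2n}\,e^{t_i/2}$-close to $E'$. Suppose it has a boundary measure with $F_{x,\tau}\le\Lambda_0$ for all $x$ and all $\tau>b_i^2$. After passing to a subsequence, the following hold.
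\begin{enumerate}
\item For every large $T$, the $(h_i,T)$-flow $D^i_t$ is regular and $K$-close to $E'$ on $(t_i,T)$.
\item For each $i$, a sequence of such slices with $T\to\infty$ and $t>T/2$ converges to an open set $Z_i\subset\{d_{D^i}\ge h_i\}$. Outside $\overline{Z_i}$, the function $d=\dist(\cdot,Z_i)$ satisfies $\Delta_\psi d\le-h_i+d/2$ in the viscosity sense.
\item $Z_i\to U$ for some $U\in\cS$. A diagonal sequence of the slices converges to $U$, with boundaries converging in the Hausdorff distance of all of $\R^{n+1}$.
\end{enumerate}
\end{pro}
\begin{proof}
Closeness to $E'$ follows from \eqref{balls}. Take $\ell$ from Lemma \ref{ends} with $\delta=\Lambda_0-\Theta_*$. Let $t^*\le T$ be maximal such that the flow is regular with entropy at most $\Lambda_1$ on $(t_i,t^*)$. For large $i$, Theorem \ref{reg} with $s=0$ gives $t^*\ge t_i+\ell+2$. Lemma \ref{ends} then gives $\lambda(M_{t^*-1})\le\Lambda_0$. If $t^*<T$, Theorem \ref{reg} with $s=t^*-1$ contradicts maximality. This proves (1).

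Since $V>0$ and $H=V-h_i-\theta t-x\cdot\nu/2$, we have
\[
\frac d{dt}\Big(\int_{M_t}e^{-|x|^2}+3\int_{D^i_t}(1+|x|)e^{-|x|^2}\Big)\le-\int_{M_t}V^2e^{-|x|^2}.
\]
The quantity in parentheses is bounded independently of $T$. So as $T\to\infty$ there are unit intervals in $(T/2,T-1)$ on which $\iint V^2e^{-|x|^2}\to0$. Along a subsequence, the flows on these intervals converge to a time-independent integral varifold with $|H_\psi|\le2h_i$ and entropy at most $\Lambda_1$.

The supports converge by the monotonicity formula, and the convergence is smooth near regular points. So the middle slices converge to an open set $Z_i$, and $H_\psi\le-h_i$ on the regular part of $\partial Z_i$. At a nearest point of $\partial Z_i$ to an exterior point, the tangent cones lie in a half-space, so that point is regular. This gives the inequality for $d$. The inclusion in (2) is \eqref{deep}.

Finally let $i\to\infty$. Allard's theorems give $Z_i\to U\in\cS$, and Lemma \ref{ends}(1) makes the convergence of the slices uniform at infinity.
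\end{proof}

\begin{Rem}
The proposition also holds with $(E')^*$ in place of $E'$. The limit is then $U^*$ for some $U\in\cS$.
\end{Rem}

\subsection{Two types of expanders}
Since $E$ is not contractible, some map $\gamma_0:S^k\to E\cap S^n$ is not null-homotopic in $E$. By \eqref{strict}, Theorem \ref{inj} applies to $E$ with $Y=S^n$. So there is $\delta_0>0$ such that
\begin{equation}\label{ess}
\gamma_0\text{ is not null-homotopic in }S^n\cap\{\dist(\cdot,E)<\delta_0\}.
\end{equation}
Fix $\rho>2K/\delta_0$ so large that $\gamma=\rho\gamma_0$ has image in $\{d_E>K+1\}$. If $E'$ is near $E$, this image lies in every open set which is $K$-close to $E'$. We call such a set \emph{null} if $\gamma$ is null-homotopic in it, and \emph{essential} otherwise.

\begin{lem}\label{stable}
Let $U_j$ be open sets which are $K$-close to $E'$. Suppose $U_j\to U\in\cS$, with boundaries converging in the Hausdorff distance of $\R^{n+1}$. Then $U_j$ has the type of $U$ for large $j$.
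\end{lem}
\begin{proof}
A null-homotopy in $U$ is compact, so it lies in $U_j$ for large $j$. A null-homotopy in $U_j$ lies in a small neighborhood of $U$. Since $\lambda(\partial U)<\Theta_*$, Theorem \ref{inj} applies with $Y=\R^{n+1}$.
\end{proof}

\begin{theorem}\label{types}
If $E'$ is sufficiently near $E$, there are an essential $U^-\in\cS$ and a null $U^+\in\cS$ with $U^-\subset U^+$, such that no other member of $\cS$ lies between them.
\end{theorem}
\begin{proof}
\emph{Step 1. A star-shaped initial set.} Put $g=\dist(\cdot,E)$. We choose $\eta$ small, then $R$ large, and then $E'$ near $E$. Consider the set
\[
E'\cup(\{g<\eta\}\cap B_R),
\]
which is star-shaped about the origin. Its boundary lies in the union of $\{g=\eta\}\cap B_R$, of $C'\setminus B_R$, and of the part of $\partial B_R$ within $\eta$ of $C$.

Nearest points on $C$ are regular. So the first piece is the image of a subset of $C\cap B_R$ under $y\mapsto y+\eta\nu$. On that subset the Jacobian is at most $1$, because $H=0$. Hence for $\tau\ge1$ this piece contributes at most $(1+c\eta)F_{x,(1+\eta)\tau}(C\cap B_R)$ to $F_{x,\tau}$. By the density bounds for $\Gamma$, the last piece has area at most $c\eta r^{n-1}$ in each ball of radius $r\ge1$, with $c$ independent of $R$. Moreover, as $E'\to E$,
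\[
\sup_{x,\ \tau\ge1}F_{x,\tau}\big((C\cap B_R)\cup(C'\setminus B_R)\big)\le\Theta_*+o(1).
\]
For bounded $(x,\tau)$ this follows from convergence of measures. For large $|x|+\tau$ it follows from $\lambda(C')<\Theta_*$.

Now smooth the Lipschitz radial function $\min\{\eta/g,R\}$ on $S^n$, and round the corner $C'\cap\partial B_R$. If $\eta$ is small, we obtain a smooth domain $E^\sharp$ such that
\begin{itemize}
\item $\partial E^\sharp$ has bounded curvature and $x\cdot\nu\ge0$;
\item $F_{x,\tau}(\partial E^\sharp)\le\Lambda_0$ for all $x$ and all $\tau\ge1$;
\item $E^\sharp$ is $1$-close to $E'$ and contains $\{g<\eta/2\}\cap B_{R-1}$.
\end{itemize}

It remains to choose $R$. Since $C$ is stationary, the solution of the ordinary level set equation with initial value $\max\{\eta/4-g,-1\}$ stays at least $\eta/4$ on $\overline E$. Solutions are stable under locally uniform convergence of uniformly bounded Lipschitz data. So for large $R$, the ordinary level set flow of $Y_R=\{g\le\eta/4\}\cap\overline B_{R-2}$ contains $\overline E\cap\overline B_{2\rho}$ at time $2$. We make all these choices so that they also work with $E^*$ and $(E')^*$ in place of $E$ and $E'$.

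\emph{Step 2. A null expander.} Let $b_i=h_i^{-2}$ and $D^i=b_iE^\sharp$. Then $H_\psi\ge-c/b_i$ on $\partial D^i$, so Proposition \ref{limit} applies. In the time variable $s=(e^t-1)/b_i^2$, the sets $b_i^{-1}e^{t/2}D^i_t$ start from $E^\sharp$ and move by mean curvature with forcing. The integral of the forcing over $0\le s\le2$ is at most $8h_i$.

The distance from their complements to the flow of $Y_R$ is initially at least $\eta/4$. By the avoidance principle it decreases by at most $8h_i$. So for large $i$, at the time $t_i'=\log(1+2b_i^2)>t_i$,
\begin{equation}\label{hold}
\overline E\cap\overline B_\rho\subset D^i_{t_i'} .
\end{equation}
Thus $\gamma$ contracts radially in $D^i_{t_i'}$. By Theorem \ref{reg} all later slices are null. By Lemma \ref{stable} the limit $U^1\in\cS$ is null.

\emph{Step 3. An essential expander.} Repeat Step 2 on the other side, and let $O_t$ be the complement of the closure of the slice at time $t$. The set $O_{t_i'}$ is $K$-close to $E'$. By \eqref{hold} for $E^*$, it meets $\overline B_\rho$ only inside $E$. So radial projection maps it into the set in \eqref{ess}, and it is essential. By Theorem \ref{reg} and Lemma \ref{stable} we obtain an essential $U^2\in\cS$.

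\emph{Step 4. Ordering.} The set $U^1\cap U^2$ is $h$-admissible for every $h$. As a boundary measure we take the sum of the areas of $\partial U^1$ and $\partial U^2$ in a large ball, and the area of $\partial(U^1\cap U^2)$ outside it. The outer part is a graph over $C'$ of small Lipschitz norm. So Proposition \ref{limit} applies with $b_i$ equal to a large constant. The limit $U^3\in\cS$ lies in $U^1\cap U^2$, and is therefore essential.

Hence there are pairs $U^-\subset U^+$ in $\cS$ with $U^-$ essential and $U^+$ null. By Corollary \ref{class} and Lemma \ref{stable} they form a compact set. Choose a pair minimizing $\int_{U^+\setminus U^-}e^{-|x|^2}$. A member of $\cS$ strictly between them would replace one of the two and decrease the integral.
\end{proof}

\section{The gap between two expanders}
In this section we find a member of $\cS$ strictly between $U^-$ and $U^+$. We use the Allen--Cahn equation
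\begin{equation}\label{AC}
\e^2\Delta_{\psi'}v=P'(v),\qquad P(v)=\tfrac14(1-v^2)^2,
\end{equation}
for a smooth weight $\psi'$. Its energy is $c_0\int(\frac\e2|Dv|^2+\frac1\e P(v))e^{\psi'}$, where $c_0$ gives the one-dimensional transition energy $1$.

\begin{theorem}[Hutchinson--Tonegawa \cite{HT}]\label{HT}
Let $v_\e$ solve \eqref{AC} in $B_R$ with $|v_\e|\le2$ and energy at most $a+o(1)$ as $\e\to0$. Then there is an integral varifold $W$ in $B_R$ with $H_{\psi'}=0$ and $\int e^{\psi'}d\|W\|\le a$, such that a subsequence of $v_\e$ converges to $\pm1$ locally uniformly off $\spt W$.
\end{theorem}
This is the Riemannian form of their theorem (see \cite{Gu}), applied to the warped product $B_R\times_{e^{\psi'}}S^1$.

\begin{proof}[The proof of Theorem \ref{main}]
\emph{Step 1. Two inner barriers.} Apply Proposition \ref{limit} with $b_i=0$ to $U^+$ and to $(U^-)^*$. Both flows are regular for all positive times.

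Every compact subset of $U^+$ lies in the early slices of the first flow. So all its slices are null, and its limit $\tilde U^+\in\cS$ is null. For the second flow, \eqref{balls} and Lemma \ref{ends} show that the complements of the early slices lie in an arbitrarily small neighborhood of $U^-$. They are essential by Theorem \ref{inj}. So the limit is $(\tilde U^-)^*$ with $\tilde U^-\in\cS$ essential.

In particular $\tilde U^+\not\subset\tilde U^-$, so $\tilde U^+$ meets $(\tilde U^-)^*$. Fix a large $i$, write $h=h_i$, and let $Z^+,Z^-$ be the sets from Proposition \ref{limit}(2) for the two flows. They have a common point $x_*$. Put $N^\pm=\{\dist(\cdot,Z^\pm)\le h/2\}$. Then
\[
N^+\subset\{d_{U^+}\ge h/2\},\qquad N^-\subset\{d_{(U^-)^*}\ge h/2\}.
\]
By Corollary \ref{class}(3) there is $R_0>|x_*|$ such that
\begin{equation}\label{cross}
N^+\setminus B_{R_0}\subset U^-,\qquad N^-\setminus B_{R_0}\subset(U^+)^* .
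\end{equation}

\emph{Step 2. Two outer barriers.} Fix $R>R_0$ and let $h'\ll h$. Let $D^+\subset U^+$ and $D^-\subset(U^-)^*$ be slices of the $(h',4)$-flows at a very small time. Their boundaries are smooth and satisfy $H_\psi>-2h'$. By Theorem \ref{reg} we may choose the time so that, as $h'\to0$, $\partial D^\pm\to\partial U^\pm$ in $B_{R+1}$ both in the Hausdorff sense and in measure.

By Corollary \ref{class}(4), $D^+\cup D^-$ contains $\overline B_{R+1}$ for small $h'$. Also $N^\pm\cap\overline B_R\subset D^\pm$. Add to $\psi$ a function whose outward normal derivative on $\partial D^\pm\cap\overline B_R$ is $2h'$. We obtain a smooth weight $\psi'$ with $\|\psi'-\psi\|_{C^1(\overline B_R)}\le3h'$ and $H_{\psi'}>0$ on $\partial D^\pm\cap\overline B_R$.

Let $q$ be a smooth odd nondecreasing truncation of $\tanh(r/\sqrt2\e)$, equal to $1$ for $r\ge\sqrt\e$, with $\e^2q''-P'(q)=O(\e^4)$. Suppose $r$ is a signed distance function with $\Delta_{\psi'}r\ge c>0$ near $\{r=0\}$. For $a=1,2$ and $v=q(r)-a\e^2$,
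\[
\e^2\Delta_{\psi'}v-P'(v)\ge c\e^2q'+a\e^2P''(q)-O(\e^4)>0,
\]
because $q'$ is of order $1/\e$ wherever $P''(q)\le1$. Let $r^\pm$ be the signed distance to $\partial D^\pm$, positive outside $D^\pm$. Define
\begin{align*}
\underline w&=q(r^-)-\e^2,&\underline v&=q\big(\tfrac h4-\dist(\cdot,Z^+)\big)-2\e^2,\\
\overline w&=-q(r^+)+\e^2,&\overline v&=-q\big(\tfrac h4-\dist(\cdot,Z^-)\big)+2\e^2 .
\end{align*}
For small $\e$, the functions $\underline w,\underline v$ are strict subsolutions of \eqref{AC} in $B_R$, and $\overline w,\overline v$ are strict supersolutions. For $\underline v$ and $\overline v$ this holds in the viscosity sense, by Proposition \ref{limit}(2). On $\overline B_R$ we have $\underline w<\overline w$, $\underline v<\overline w$ and $\underline w<\overline v$. By \eqref{cross},
\begin{equation}\label{order}
\underline v<\underline w\ \text{ off }N^+\cap B_{R_0},\qquad \overline w<\overline v\ \text{ off }N^-\cap B_{R_0}.
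\end{equation}

\emph{Step 3. A threshold solution.} For $-1\le s\le R$, let $p_s$ equal $2$ for $|x|\le s$, equal $-2$ for $|x|\ge s+\e$, and be affine in $|x|$ in between. Put $w_s=\max\{\underline w,\min\{\overline w,p_s\}\}$. Then $w_{-1}=\underline w$ and $w_R=\overline w$.

Run the parabolic flow of \eqref{AC} from $w_s$, keeping the boundary values of $w_s$. It stays between $\underline w$ and $\overline w$. Let $I^+$ be the set of $s$ for which it is at some time greater than $\underline v$ on all of $\overline B_R$. Let $I^-$ be the set of $s$ for which it is at some time less than $\overline v$ on all of $\overline B_R$. These sets are open, with $R\in I^+$ and $-1\in I^-$. Each inequality persists once it holds, and $\underline v(x_*)>\overline v(x_*)$. So $I^+$ and $I^-$ are disjoint, and some $s$ belongs to neither.

For this $s$, a subsequential limit of the flow is a solution $v_\e$ of \eqref{AC} with $\underline w\le v_\e\le\overline w$. Its energy is at most that of $w_s$, and $\max(\underline v-v_\e)\ge0$. By \eqref{order} this maximum is attained at some $x^+\in N^+\cap B_{R_0}$. At that point $v_\e\le\underline v$ and $P'(v_\e)>P'(\underline v)$. Since $P'$ increases on $[1/\sqrt3,\infty)$, and arguing in the same way with $\overline v$, we obtain
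\begin{equation}\label{points}
v_\e(x^+)<1/\sqrt3,\qquad v_\e(x^-)>-1/\sqrt3,\qquad x^\pm\in N^\pm\cap B_{R_0}.
\end{equation}

\emph{Step 4. Passing to the limit.} Let $\e\to0$ using Theorem \ref{HT}, and then let $h'\to0$. We obtain an integral varifold $W_R$ in $B_R$ with $H_\psi=0$, supported in $\overline{U^+}\setminus U^-$. Write $|\cdot|_\psi$ for area with weight $e^\psi$. The energy of $w_s$ gives
\[
|W_R|_\psi\le\sup_{0\le s\le R}\Big(|\partial U^+\cap\overline B_s|_\psi+|\partial U^-\cap\overline B_R\setminus B_s|_\psi+c\,|\partial B_s\cap\overline{U^+}\setminus U^-|_\psi\Big).
\]
The quantity $|C'\cap B_R|_\psi$ has order $R^{n-2}e^{R^2/4}$. By Corollary \ref{class}(3) the last term is $O(R^{n-4}e^{R^2/4})$. With Lemma \ref{ends}(1) we get
\begin{equation}\label{mass}
|W_R|_\psi\le(1+o(1))\,n\,|C'\cap B_1|\int_0^Re^{r^2/4}r^{n-1}dr\qquad(R\to\infty).
\end{equation}

Let $m(r)=\|W_R\|(B_r)$. The mean curvature vector of $W_R$ is $x^\perp/2$, so testing with radial fields shows that $r^{-n}m(r)$ is nondecreasing. Hence $dm\ge n\,r_0^{-n}m(r_0)\,r^{n-1}dr$ on $(r_0,R)$. By \eqref{mass}, $m(r_0)\le(1+o(1))|C'\cap B_{r_0}|$ for each fixed $r_0$. So a subsequence of $W_R$ converges to an integral varifold $W$ in $\R^{n+1}$ with $H_\psi=0$ and
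\[
\|W\|(B_r)\le|C'\cap B_r|\qquad\text{for all }r .
\]
A diagonal sequence of the solutions converges to $\pm1$ locally uniformly off $\spt W$. Let $U$ be the open set where the limit is $1$. It contains $U^-$, and the limit is $-1$ on $(U^+)^*$.

Every blow-down of $W$ is supported in $C'$, and has multiplicity at least one because $\spt W$ separates $U^-$ from $(U^+)^*$. By the mass bound it equals $C'$. Huisken's formula for the flow $\sqrt s\,W$ gives $\lambda(W)\le\lambda(C')$, so $W$ has multiplicity one.

By Lemma \ref{ends} the end of $W$ is a single graph. As in Corollary \ref{class}, the regular part of $W$ is therefore connected. It separates the two phases along the end, and hence everywhere. Thus $U\in\cS$ and $U^-\subset U\subset U^+$.

By \eqref{points}, some point of $N^+\subset U^+$ is not in $U$, and some point of $N^-\subset(U^-)^*$ is not in $U^*$. So $U$ differs from both $U^+$ and $U^-$. This contradicts Theorem \ref{types} and proves Theorem \ref{main}.
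\end{proof}

\section{The constant $\sqrt2$ is optimal}
Let $a_n$ be the infimum of the densities of topologically nontrivial minimal cones in $\R^{n+1}$.

\begin{theorem}
If $p,q\ge1$ and $p+q=n-1$, then $\lambda_n\le a_n\le\lambda_p\lambda_q/\lambda_{n-1}$. In particular $a_n\to\sqrt2$ as $n\to\infty$.
\end{theorem}
\begin{proof}
The lower bound is Theorem \ref{main}. The sides of the Clifford hypersurface $S^p(\sqrt{p/(n-1)})\times S^q(\sqrt{q/(n-1)})$ have the homotopy types of $S^p$ and $S^q$. Since $k^{k/2}|S^k|=(2\pi e)^{k/2}\lambda_k$, its cone has density $\lambda_p\lambda_q/\lambda_{n-1}$. Let $p,q\to\infty$.
\end{proof}

\begin{Rem}
We do not determine $a_n$ in a fixed dimension. For the cones they treat, \cite{IW,BW} obtain better dimension-dependent constants from finer topological information. Theorem \ref{main} also says nothing about cones with contractible sides. Such cones exist by Hsiang \cite{Hs}, and Cui \cite{Cui} has recently shown that some of them are area minimizing.
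\end{Rem}

\appendix
\section{A maximum principle for translating graphs}
We prove the estimate used in Theorem \ref{reg}. Bounds for $|A|/H$ by elliptic regularization are due to White \cite{Wh15} and to Haslhofer and Hershkovits \cite{HH}. Here the lower bound on the speed gives an interior estimate which needs no regularity of $\partial D$.

\begin{theorem}\label{app}
Let $u$ be the solution in Proposition \ref{exist}, and let $V=1/\omega$. On the graph $G=\{z=u/\e\}$,
\[
|A|\le c(n,L)\Big(\frac V{\min\{u,1\}}+|D\psi|\Big).
\]
\end{theorem}
\begin{proof}
Put $\Psi=\psi-z/\e$, $\beta=h+\theta u$ and $\cL=\Delta_G+\nabla\Psi\cdot\nabla$. Let $\nu_z=\nu\cdot\partial_z$, and let $\xi$ be the tangential part of $\partial_z$. Equation \eqref{dir} says $H_\Psi=-\beta$, and $V=\nu_z/\e$. We have $\nabla u=\e\xi$ and $\nabla V=A\xi/\e$. The Jacobi equation for vertical translations and a direct computation give
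\[
\cL V\le-|A|^2V+\tfrac12V,\qquad \cL u=-1+\e\beta\nu_z\ge-1 .
\]

Let $-\varkappa$ be the least principal curvature. Since $H\le V+|D\psi|$,
\begin{equation}\label{Ak}
|A|\le c\,(\max\{\varkappa,0\}+V+|D\psi|).
\end{equation}
In cases (E) and (G), let $\Psi''$ be the tangential part of $D^2\Psi$. Simons' identity reads
\[
\cL A=-|A|^2A-\beta A^2+\big(\theta\e\nu_z+D^2\Psi(\nu,\nu)\big)A-\Psi''A-A\Psi'' .
\]
In case (S) there is an additional term $O(|A|+V)$, since $\partial_z$ is parallel. Using \eqref{Ak} in that case, we find in all cases that
\[
\cL\varkappa\ge-|A|^2\varkappa-c(\varkappa+V)\qquad\text{where }\varkappa>0,
\]
in the barrier sense.

Let $a=\frac12(1+L^2)^{-1/2}$, so that $V\ge2a$. Put $f=\varkappa/(V-a)$ and $\zeta=1-e^{\sigma-u}$, where $\sigma>0$. The set $\{u\ge\sigma\}$ is compact in $D$. On it $|\nabla\zeta|\le1$ and $\cL\zeta\ge-2$.

Suppose $\zeta f$ has a maximum greater than $1$ on this set. At that point $f>1$ and $\nabla\log\varkappa=\nabla\log(V-a)-\nabla\log\zeta$. Also $\nabla V\cdot\nabla u=A(\xi,\xi)\ge-\varkappa$. Therefore
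\begin{align*}
0\ge\cL\log(\zeta f)&=\frac{\cL\varkappa}\varkappa-\frac{\cL V}{V-a}+\frac{2\nabla V\cdot\nabla\zeta}{(V-a)\zeta}+\frac{\cL\zeta}\zeta-\frac{2|\nabla\zeta|^2}{\zeta^2}\\
&\ge\frac{a|A|^2}{V-a}-c-\frac{2f+2}\zeta-\frac2{\zeta^2}.
\end{align*}
The first term in the last line is at least $a^2f^2$. Multiplying by $\zeta^2$ gives $\zeta f\le c(n,L)$. Let $\sigma\to0$ and apply \eqref{Ak}.
\end{proof}

\end{document}
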